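\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,dsfont}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathds 1}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Des}{Des}

\title[Noise sensitivity in every dimension]{Noise sensitivity of passage times in first-passage percolation in every dimension}
\author{Claude}
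\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider first-passage percolation on $\Z^d$, $d\ge2$, with independent weights taking two positive values. The smaller value has probability below the threshold for oriented percolation.

We prove that the passage time between two distant points is noise sensitive. After any fixed positive proportion of the weights is resampled, it is asymptotically independent of, and uncorrelated with, its former value. In particular, the event that it exceeds its median is noise sensitive. The result holds in every dimension, uniformly in the direction and in the threshold, and also for passage times between sets. Nothing is assumed about the limit shape.

The proof studies the weights along the geodesic, conditioned on the path and on all other weights. If the sum of the squared influences did not tend to zero, their partial sums would have to be both almost diffusive and polynomially subdiffusive.
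\end{abstract}

\maketitle

\section{Introduction}

In first-passage percolation, the edges $e$ of $\Z^d$ carry independent weights $t_e$ with a common distribution $G$. The \emph{passage time} $T(A,B)$ between two sets of vertices is the least total weight of a path joining them, and a path that attains it is a \emph{geodesic}. The book \cite{ADH} surveys the subject.

Throughout the paper $d\ge2$, and we assume that
\begin{equation}\label{ass}
G(\{a\})=1-p,\qquad G(\{b\})=p,\qquad 0<a<b<\infty,\qquad 0<1-p<\vec p_c(d). \tag{ATO}
\end{equation}
Here $\vec p_c(d)$ is the critical probability of oriented bond percolation on $\Z^d$. Since $\vec p_c(2)>1/2$, the uniform distribution on $\{a,b\}$ is allowed in the plane.

\subsection{Noise sensitivity and influences}

For $\ep\in(0,1]$, form $t^\ep$ from $t=(t_e)_e$ by resampling each weight independently with probability $\ep$. Following Benjamini--Kalai--Schramm \cite{BKS99}, Boolean functions $F_n$ of the weights are called \emph{noise sensitive} if $\Cov(F_n(t),F_n(t^\ep))\to0$ for every $\ep$.

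Let $\partial_eF$ be the value of $F$ with $t_e=b$ minus its value with $t_e=a$. The \emph{influence} of $e$ is $\Inf_e(F):=\E|\partial_eF|$. The BKS theorem says that Boolean functions with $\sum_e\Inf_e(F_n)^2\to0$ are noise sensitive.

Benjamini asked whether the event that a planar passage time exceeds its median is noise sensitive; see \cite{AR}. We answer this question, and its analogue in every dimension.

\subsection{Main results}

A sequence of pairs $(A_n,B_n)$ of nonempty finite subsets of $\Z^d$ is \emph{admissible} if
\[
\dist(A_n,B_n)\to\infty\qquad\text{and}\qquad \log|A_n|=o(\dist(A_n,B_n)).
\]
The main example is $A_n=\{0\}$ and $B_n=\{x_n\}$, for any sequence with $|x_n|\to\infty$. Another is a pair of opposite faces of $[0,n]^d$.

\begin{thm}\label{thm:main}
Assume \eqref{ass}. Let $(A_n,B_n)$ be admissible and put $T_n:=T(A_n,B_n)$.
\begin{enumerate}
\item We have
\[
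\lim_{n\to\infty}\ \sup_{q\in\mathbb R}\ \sum_e\Inf_e\big(\one\{T_n>q\}\big)^2=0 .
\]
Hence the events $\{T_n>q_n\}$ are noise sensitive for every sequence $(q_n)$.
\item We have $\sum_e\Inf_e(T_n)^2=o(\var T_n)$, and for every $\ep\in(0,1]$,
\[
\lim_{n\to\infty}\Corr\big(T_n(t),T_n(t^\ep)\big)=0 .
\]
\end{enumerate}
\end{thm}

It follows that the whole noisy environment gives asymptotically no information on the joint distribution function of finitely many long passage times.

\begin{cor}\label{cor:joint}
Assume \eqref{ass} and let $T_n^1,\dots,T_n^k$ be the passage times of $k$ admissible sequences. For every $\ep\in(0,1]$,
\[
\sup_{q_1,\dots,q_k}\ \sup_{E}\ \Big|\Cov\Big(\one\{T_n^j(t)>q_j\text{ for all }j\},\ \one\{t^\ep\in E\}\Big)\Big|\longrightarrow0,
\]
where $E$ ranges over all measurable sets of environments.
\end{cor}

One input to the proof is the following anti-concentration statement. The bounds of this type in \cite{NP,DHHX,Elboim} are planar, so we include a proof.

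\begin{prop}\label{prop:smallball}
In the setting of Theorem~\ref{thm:main}, $\sup_q\P(T_n\in[q,q+1])\to0$. In particular $\var T_n\to\infty$.
\end{prop}

\subsection{Remarks and extensions}

Some upper bound on $G(\{a\})$ is necessary. Suppose that $d=2$ and $G(\{a\})>\vec p_c(2)$. The event $\{T(0,(n,n))\le 2an\}$ then has probability bounded away from zero. It forces one of two fixed edges to have weight $a$, so it is not noise sensitive.

Part (2) of Theorem~\ref{thm:main} shows that the lower bound $\var T_n\ge c\sum_e\Inf_e(T_n)^2$, in the form going back to Wehr--Aizenman \cite{WA} and Newman--Piza \cite{NP}, never has the right order.

Our argument is qualitative. Decorrelation is expected to begin when $\ep$ is of order $\var(T_n)/\dist(A_n,B_n)$ for point-to-point times (compare \cite{ADS}), and we do not reach this scale. We treat only two-valued weights. Our paths are unrestricted, so the face-to-face time above is not confined to the box.

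\subsection{Comparison with previous works}

Ahlberg--de la Riva \cite{AR} proved noise sensitivity for the left-right crossing time of an $n\times n$ square, among paths whose vertical displacement is at most $n^{1/22-\ep}$. Dembin--Elboim \cite{DE}, whose paper is our starting point, allowed displacement $n^{1/2-\ep}$. They treated the unconstrained crossing under unproved assumptions on the limit shape. Both papers write the crossing time as a minimum over many translates of a thin rectangle. As noted in \cite{DE}, invariance under transversal translations also makes the crossing problem easier in higher dimensions. A point-to-point time has neither feature.

Ahlberg--Hillairet--Toropova \cite{AHT} proved noise sensitivity of the point-to-point time in planar last-passage percolation with geometric weights, which is exactly solvable. They also extended the BKS theorem to real-valued functions. Himwich--Parekh \cite{HP} showed that the directed landscape is a black noise. For first-passage percolation, noise sensitivity of the passage time is listed as open in \cite{Nguyen}. Theorem~\ref{thm:main} uses neither solvability, nor planarity, nor the limit shape.

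Several ideas are borrowed. The martingale bound in Lemma~\ref{lem:test} is in the spirit of \cite{NP}. Smoothness of influences under translations is exploited by Dembin--Elboim--Peled \cite{DEP}. The averaging over endpoints in Section~\ref{sec:upper} is the trick of \cite{BKS03}, used across scales in \cite{ABR}. Deducing log-concavity of height differences from the lattice condition is standard for random surfaces \cite{Sheffield}. Placing a rare favourable stretch at one of many positions, as in Section~\ref{sec:smallball}, is inspired by the work of Junk--Lacoin \cite{JL} on directed polymers.

\subsection{Sketch of proof}

Condition on the geodesic $\gamma$ and on all weights outside a segment $I$ of it. The weights on $I$ are then Bernoulli variables subject to upper bounds on their sums over intervals. Let $v(I)$ be the conditional variance of their total.

We first show that $v(I)\to\infty$ as $I$ gets longer. Lowering weights on a geodesic keeps it a geodesic, so we may ask for the entropy cost of lowering, per unit of time gained. Choosing the lowered stretch at random among many positions reduces this cost by a fixed proportion. The reason is that only polynomially many geodesics of a given length start at a vertex. Iterating makes the cost arbitrarily small, which gives Proposition~\ref{prop:smallball}.

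By this proposition, the influences vary slowly in space. We use them to weight the points of $\gamma$, and obtain a measure $\bM$ whose total mass dominates the sum of squared influences. A martingale inequality provides the key property of $\bM$. If an event at an edge is rare, and can be recognised before that edge is explored, then it has small $\bM$-mass.

Suppose that the mass of $\bM$ does not tend to zero. We apply the key property twice.

\emph{Upper bound.} Few edges can be recognised in advance as lying on the geodesics to many vertices. Averaging over endpoints then gives $v(I)\le|I|^{1-c}$ under $\bM$.

\emph{Lower bound.} For a fixed vertex $z$, take a block on the geodesic to $z$. The rank of its weight within its conditional law is centred. If $\gamma$ continues through $z$, the continuation adds constraints that can only lower this rank. A downward bias at many scales would be a rare and recognisable event. So there are long ranges of scales with almost no bias, and at these scales the blocks are almost uncorrelated. This gives $v(I)\ge|I|^{1-o(1)}$, a contradiction.

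\subsection{Organization of the paper}

Section~\ref{sec:weights} describes the conditional law of the weights on a geodesic, and Section~\ref{sec:smallball} proves Proposition~\ref{prop:smallball}. Section~\ref{sec:reduction} constructs $\bM$ and reduces the main results to a bound on its mass. Sections~\ref{sec:upper} and~\ref{sec:lower} contain the upper and the lower bound.

\section{The weights along a geodesic}\label{sec:weights}

We rescale so that $b-a=1$ and write $t_e=a+X_e$. The edge $e$ is \emph{heavy} if $X_e=1$ and \emph{light} otherwise. Put $\kappa:=b/a$. For a path $I$, let $|I|$ be its number of edges and $S(I)$ its number of heavy edges. Distances are graph distances. The constants $c,C>0$ depend only on $d$ and $G$ unless we say otherwise. We usually drop the index $n$ from $A_n$, $B_n$ and $T_n$.

\subsection{Canonical geodesics}

Enumerate the edges as $e_1,e_2,\dots$. Give $e_i$ the cost $(t_{e_i},2^{-i})$, add costs along paths, and compare them lexicographically. Between two disjoint finite sets there is then a unique cheapest path, the \emph{canonical geodesic}. We write $\gamma=(\gamma_0,\gamma_1,\dots)$ for the one from $A$ to $B$. A path is \emph{canonical} if it is the canonical geodesic between its endpoints. We use three facts freely.
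\begin{itemize}
\item Subpaths of a canonical geodesic are canonical.
\item A canonical geodesic remains so when weights on it are lowered, or weights off it are raised.
\item A geodesic between points at distance $r$ has at most $\kappa r$ edges. So whether a path $I$ is canonical depends only on the edges within distance $\kappa|I|$ of it.
\end{itemize}

The next result is a special case of the pattern theorem of Jacquet \cite{Jacquet}, which develops the method of van den Berg--Kesten \cite{vdBK}. It is our only use of the bound $1-p<\vec p_c(d)$.

\begin{thm}[\cite{Jacquet}]
Under \eqref{ass} there is $\alpha>0$ such that, for all $x\in\Z^d$, the probability that some geodesic from $0$ to $x$ has fewer than $\alpha|x|$ heavy edges is at most $Ce^{-c|x|}$.
\end{thm}

After decreasing $\alpha$, a union bound over the endpoint gives, for all $z$ and $N$,
\begin{equation}\label{eq:heavy}
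\P\big(\text{some geodesic $I$ from $z$ has $|I|=N$ and $S(I)<\alpha N$}\big)\le Ce^{-cN}.
\end{equation}

\subsection{Walks with interval constraints}

Let $\Gamma=(\Gamma(u,v))_{0\le u<v\le N}$ be an array with entries in $\{0,1,\dots,\infty\}$. We denote by $\nu_\Gamma$ the law of independent Bernoulli$(p)$ variables $x_1,\dots,x_N$ conditioned on
\[
x_{u+1}+\dots+x_v\le\Gamma(u,v)\qquad\text{for all }u<v .
\]
We write $S:=x_1+\dots+x_N$.

Let $\pi$ be a self-avoiding path from $A$ to $B$ in a subgraph of $\Z^d$. Contract $A$ and $B$ to the two ends of $\pi$. A \emph{bypass} is a self-avoiding path in the subgraph that joins two vertices of $\pi$ and uses no edge and no other vertex of $\pi$. Its \emph{span} is the part of $\pi$ between its endpoints.

\begin{lem}\label{lem:cond}
The path $\pi$ is the canonical geodesic from $A$ to $B$ in the subgraph if and only if every bypass costs more than its span. Given this event and all the weights off a subpath $I$ of $\pi$, the variables $(X_e)_{e\in I}$ have a law of the form $\nu_\Gamma$. Each bypass whose span shares an edge with $I$ contributes one constraint, on the common interval.
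\end{lem}

\begin{proof}
The condition is clearly necessary. Conversely, any other self-avoiding path from $A$ to $B$ consists of bypasses and edges of $\pi$. Replacing each bypass by its span gives a cheaper walk, and this walk covers $\pi$. Finally, once the weights off $\pi$ are fixed, the condition for one bypass is an upper bound on the number of heavy edges in its span.
\end{proof}

\begin{lem}\label{lem:lattice}
Let $\Gamma$ and $\Gamma'$ be two arrays of the same size.
\begin{enumerate}
\item Under $\nu_\Gamma$, the law of $S$ is log-concave and its support is an interval.
\item Suppose that $\Gamma'\le\Gamma$, with equality when $0<u<v<N$. Then $S$ is stochastically smaller under $\nu_{\Gamma'}$ than under $\nu_\Gamma$.
\item Suppose that $\Gamma'=\Gamma$ when $v<N$, and that $\Gamma-r\le\Gamma'\le\Gamma+r$ for an integer $r$. Then for all $s$,
\[
\nu_\Gamma(S\le s-r)\le\nu_{\Gamma'}(S\le s)\le\nu_\Gamma(S\le s+r).
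\]
\end{enumerate}
\end{lem}

\begin{proof}
Call $h:\{0,\dots,N\}\to\Z$ \emph{$\Gamma$-feasible} if its increments lie in $\{0,1\}$ and $h_v-h_u\le\Gamma(u,v)$ for all $u<v$. Each of these conditions bounds a difference, so each is preserved by $\vee$ and $\wedge$. The weight $\mathsf m(h):=(p/(1-p))^{h_N-h_0}$ satisfies $\mathsf m(h)\mathsf m(h')=\mathsf m(h\vee h')\mathsf m(h\wedge h')$. The four functions theorem \cite[Chapter 6]{AS} therefore gives
\begin{equation}\label{eq:four}
\mathsf m(\mathcal A)\,\mathsf m(\mathcal B)\le\mathsf m(\mathcal A\vee\mathcal B)\,\mathsf m(\mathcal A\wedge\mathcal B)
\end{equation}
for finite families $\mathcal A$ and $\mathcal B$. If one value of $h$ is fixed, the increments of a feasible $h$ drawn according to $\mathsf m$ have law $\nu_\Gamma$.

For (1), apply \eqref{eq:four} to the feasible functions with $(h_0,h_N)=(0,s+1)$ and those with $(h_0,h_N)=(1,s)$. This gives $\nu_\Gamma(S=s+1)\nu_\Gamma(S=s-1)\le\nu_\Gamma(S=s)^2$. The support is an interval because the constraints define a decreasing set.

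For (2), first tighten the constraints with $u=0$. When $h_0=0$ is fixed, this conditions on a decreasing event, so $S=h_N$ decreases stochastically by the FKG inequality. Then tighten those with $v=N$. When $h_N=0$ is fixed, this conditions on an increasing event, so $S=-h_0$ decreases.

For (3), let $\mathcal A$ be the $\Gamma$-feasible functions with $h_N=r$, and let $\mathcal B$ be the $\Gamma'$-feasible functions with $h_N=0$. Since $r-\Gamma(u,N)\ge-\Gamma'(u,N)$, we have $\mathcal A\vee\mathcal B\subseteq\mathcal A$ and $\mathcal A\wedge\mathcal B\subseteq\mathcal B$. Apply \eqref{eq:four} to $\mathcal A$ and $\mathcal B\cap\{h_0\ge-s\}$. We get $\nu_{\Gamma'}(S\le s)\le\nu_\Gamma(S\le s+r)$. The other inequality follows by symmetry.
\end{proof}

Let $S$ be a log-concave integer variable with largest atom $\eta$, and put $\sigma:=1+\sqrt{\var S}$. On each side of the mode, the atoms drop below $\eta/2$ within distance $2/\eta+1$, and from there on they decay geometrically. Together with Chebyshev's inequality, this gives
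\begin{equation}\label{eq:lc}
\frac c\sigma\le\eta\le\frac C\sigma,\qquad \E e^{c|S-\E S|/\sigma}\le2,\qquad \E|S-S^*|\ge c\sigma-1,
\end{equation}
where $S^*$ is an independent copy of $S$.

For a subpath $I$ of $\gamma$, let $\nu_I$ be the conditional law of its weights given $\gamma$ and the weights off $I$. Define
\[
v(I):=\var_{\nu_I}S(I),\qquad \sigma(I):=1+\sqrt{v(I)} .
\]
For $I'\subseteq I$, the law of total variance and the first bound in \eqref{eq:lc} give
\begin{equation}\label{eq:mono}
\E_{\nu_I}v(I')\le v(I),\qquad \E_{\nu_I}\sigma(I')\le\sigma(I),\qquad \frac1{\sigma(I)}\le C\,\E_{\nu_I}\frac1{\sigma(I')} .
\end{equation}

\section{Small ball probability bound}\label{sec:smallball}

The aim of this section is the following local statement. We write $\nu_I(E)$ for the probability of $E$ when the weights on $I$ are redrawn from $\nu_I$.

\begin{prop}\label{prop:spread}
For every $\ep>0$ there are constants $c_\ep,C_\ep>0$ and events $E_N(z)$ with the following properties. The event $E_N(z)$ depends only on the edges within distance $CN$ of $z$, and its probability is at most $C_\ep e^{-c_\ep N}$. Every subpath $I$ of $\gamma$ with $N$ edges and first vertex $z$ satisfies
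\[
\frac1{\sigma(I)}\le\ep+C_\ep\,\nu_I(E_N(z)).
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:smallball}]
Take $I=\gamma$. Since $T=a|\gamma|+S(\gamma)$, the first bound in \eqref{eq:lc} gives
\[
\P(T\in[q,q+1])\le C\,\E\frac1{\sigma(\gamma)}\le C\ep+CC_\ep\sum_{z\in A}\ \sum_{N\ge\dist(A,B)}\P(E_N(z)).
\]
The last term tends to zero by admissibility.
\end{proof}

\subsection{The cost of lowering}

An \emph{$(\ell,m)$-pattern} is a random subset of $\{1,\dots,\ell\}$ with exactly $m\ge1$ elements, independent of the environment. To \emph{apply} it to a path $I$ with $\ell$ edges is to make the edges in those positions light. Let $\mathsf K(x,x')$ be the resulting transition kernel on $\{0,1\}^I$, and let $\mathsf p$ be the Bernoulli product measure.

Let $\mathcal D_I$ be the set of $x\in\{0,1\}^I$ for which $I$ is canonical when it carries the values $x$, all other weights being the actual ones. Define
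\[
f_I(x'):=\sum_{x\in\mathcal D_I}\frac{\mathsf p(x)}{\mathsf p(x')}\,\mathsf K(x,x').
\]
This function depends on the environment only through the weights off $I$. With $\lambda_0:=-\log(1-p)$ we have $f_I\le e^{\lambda_0m}$. Let $X_I$ denote the actual values on $I$, and put
\[
\cost(I):=\sum_{x'}\mathsf K(X_I,x')\log_+f_I(x')\ \in[0,\lambda_0m].
\]
We have $\E f_I(X_I)=\P(I\text{ is canonical})$, and a canonical path is determined by its endpoints. Summing over the self-avoiding paths with $\ell$ edges from a vertex $z$, we get
\begin{equation}\label{eq:count}
\E\sum_{I}f_I(X_I)\le(2\ell+1)^d .
\end{equation}

\begin{lem}\label{lem:compose}
Let $I$ be canonical, let $I_1,\dots,I_K$ be edge-disjoint subpaths of $I$, each equipped with a pattern, and let $x'\le X_I$.
\begin{enumerate}
\item For the pattern on $I$ that applies these patterns independently, $f_I(x')\le\prod_if_{I_i}(x'_{I_i})$.
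\item For the pattern on $I$ that applies only one of them, chosen uniformly, $f_I(x')\le\frac1K\sum_if_{I_i}(x'_{I_i})$.
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to show that if $x\in\mathcal D_I$ and $x\ge x'$, then $x_{I_i}\in\mathcal D_{I_i}$. Start from $x$ and lower the values on $I\setminus I_i$ to those of $x'$. The path $I$ stays canonical, and hence so does $I_i$. Now raise those values to the actual ones. This keeps $I_i$ canonical.
\end{proof}

Say that $\lambda>0$ is \emph{achievable} if for every $\ep>0$ there are an $(\ell,m)$-pattern and constants $c_\ep,C_\ep$ with the following property. For all $z$ and $N$, with probability at least $1-C_\ep e^{-c_\ep N}$, every canonical path $I$ with $N$ edges from $z$ satisfies
\begin{equation}\label{eq:ach}
\sum_{I'\subseteq I,\ |I'|=\ell}\big(\cost(I')-\lambda m\big)_+\le\ep mN .
\end{equation}
The sum is over all subpaths with $\ell$ edges.

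\begin{lem}\label{lem:ach}
Every $\lambda>0$ is achievable.
\end{lem}

\begin{proof}
Every $\lambda\ge\lambda_0$ is achievable with $\ell=m=1$. We show that if $\lambda$ is achievable, then so is $\lambda':=(1-\frac1{5d})\lambda$.

Fix $\ep$ and a pattern satisfying \eqref{eq:ach}. Let $k$ be a large integer and set
\[
M:=km,\qquad K:=\lfloor e^{\lambda M/(4d)}\rfloor,\qquad L:=Kk\ell .
\]
As $k\to\infty$ we have $\log L\sim\lambda M/(4d)$. So for large $k$,
\begin{equation}\label{eq:KL}
L^{3d}\le e^{\lambda M}/K\qquad\text{and}\qquad\log(K/2)\ge\lambda M/(5d).
\end{equation}
Divide a path with $L$ edges into $K$ \emph{slots}, each made of $k$ \emph{blocks} with $\ell$ edges. The \emph{slot pattern} applies the old pattern independently to the $k$ blocks of a slot. The new $(L,M)$-pattern applies the slot pattern to one uniformly chosen slot.

Call a canonical path with $L$ edges \emph{exceptional} if one of its slots $U$ has $f_U(X_U)>L^{3d}$, where $f_U$ refers to the slot pattern. Let $I''$ be canonical and not exceptional. Apply the new pattern to it, and let $x'$ be the result. Let $Y$ be the sum of $\log_+f_{I'}(x'_{I'})$ over the blocks $I'$ of the chosen slot. The other slots are unchanged, so Lemma~\ref{lem:compose} and \eqref{eq:KL} give
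\[
f_{I''}(x')\le\frac{e^Y}K+L^{3d}\le\frac{e^Y+e^{\lambda M}}K,\qquad\text{whence}\qquad\log_+f_{I''}(x')\le\lambda'M+(Y-\lambda M)_+ .
\]
Given the slot, $Y$ is a sum of $k$ independent variables in $[0,\lambda_0m]$, whose means are the costs of the blocks. Therefore
\begin{equation}\label{eq:newcost}
\cost(I'')-\lambda'M\le\frac1K\sum_{\text{blocks $I'$ of }I''}\big(\cost(I')-\lambda m\big)_++\lambda_0m\sqrt k .
\end{equation}

It remains to count exceptional subpaths. Tile $\Z^d$ by cubes of side $L$. Call a cube \emph{bad} if some self-avoiding path $U$ with $k\ell$ edges, starting within distance $L$ of the cube, has $f_U(X_U)>L^{3d}$. By \eqref{eq:count}, a cube is bad with probability at most $CL^{-d}$. Badness depends only on the edges within distance $CL$.

A path with $N$ edges from $z$ meets a connected set of at most $C(N/L+1)$ cubes, and there are at most $e^{C(N/L+1)}$ such sets. So if $k$ is large, then with probability at least $1-Ce^{-N/L}$ none of these sets contains more than $\ep N/L$ bad cubes. A geodesic has at most $CL$ vertices in one cube. On this event, every canonical path with $N$ edges from $z$ has at most $C\ep N$ exceptional subpaths.

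Now sum over the subpaths $I''$ of $I$ with $L$ edges. We use \eqref{eq:newcost} for those that are not exceptional, and the bound $\lambda_0M$ for the others. Each $I'$ is a block of at most $Kk$ of them, so
\[
\sum_{I''}\big(\cost(I'')-\lambda'M\big)_+\le k\ep mN+\lambda_0m\sqrt k\,N+C\ep\lambda_0MN\le C\ep MN
\]
for large $k$. Since $\ep$ is arbitrary, $\lambda'$ is achievable.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:spread}}

We may assume that $\ep<1/2$. Take a pattern satisfying \eqref{eq:ach} with $\lambda=\ep$. Let $E_N(z)$ be the event that some canonical path with $N$ edges from $z$ violates \eqref{eq:ach} or has fewer than $\alpha N$ heavy edges. For $N$ below a constant $N_0(\ep)$, let $E_N(z)$ be the sure event instead. These events have the required locality, and the required probability by \eqref{eq:heavy}.

Fix $I$ and write $\nu=\nu_I$. We may assume that $\nu(E_N(z))\le\ep$, as otherwise the bound is trivial. Given an offset $o\in\{0,\dots,\ell-1\}$, discard the first $o$ edges of $I$ and cut the rest into consecutive blocks of $\ell$ edges, ignoring the remainder. Draw the weights from $\nu$ and apply the pattern independently to each block. Let $\nu_o$ be the law of the result.

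The measure $\nu$ is $\mathsf p$ conditioned on a decreasing subset of $\mathcal D_I$. Hence $d\nu_o/d\nu\le f_I$, where $f_I$ refers to the combined pattern. By Lemma~\ref{lem:compose}, the relative entropy satisfies
\[
\mathrm{KL}(\nu_o\,\|\,\nu)\le\E_\nu\sum_{\text{blocks }I'}\cost(I').
\]
On the other hand, the entropy inequality and the exponential bound in \eqref{eq:lc} give
\[
\frac c{\sigma(I)}\big(\E_\nu S-\E_{\nu_o}S\big)\le\mathrm{KL}(\nu_o\,\|\,\nu)+\log2 .
\]
Average over $o$. Each edge, apart from the first and last $\ell$, is selected with probability $m/\ell$. Each subpath with $\ell$ edges is a block for exactly one offset. Multiplying by $\ell/m$, we obtain
\[
\frac c{\sigma(I)}\big(\E_\nu S-2\ell\big)\le\frac1m\,\E_\nu\sum_{I'\subseteq I,\ |I'|=\ell}\cost(I')+\ell\le(2+\lambda_0)\ep N+\ell .
\]
Since $\E_\nu S\ge\alpha N/2$, this gives $1/\sigma(I)\le C\ep$ once $N_0(\ep)$ is large. Renaming $\ep$ completes the proof. \qed

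\section{Reduction to a weighted measure}\label{sec:reduction}

\subsection{Two inequalities for product measures}

In this subsection $F$ is a function of finitely many weights. Let $P_u$ be the operator that resamples each weight with probability $1-e^{-u}$. The first lemma is a real-valued form of the BKS theorem; see \cite{AHT} for a result of this kind. We include the short hypercontractive proof.

\begin{lem}\label{lem:BKS}
For every $u>0$ there are $\theta\in(0,1)$ and $C_u$ such that
\[
\var(P_uF)\le C_u\Big(\sum_e\Inf_e(F)^2\Big)^\theta\var(F)^{1-\theta}.
\]
\end{lem}

\begin{proof}
Put $F_e:=(X_e-p)\partial_eF$. The Fourier--Walsh expansion shows that
\[
\var(P_uF)\le\sum_e\|P_uF_e\|_2^2\qquad\text{and}\qquad\sum_e\|P_{u/2}F_e\|_2^2\le\frac{\var F}u .
\]
By hypercontractivity for biased product measures \cite[Chapter 10]{OD}, there is $r\in(1,2)$ with $\|P_uF_e\|_2\le\|P_{u/2}F_e\|_r$. By interpolation, this is at most $\|F_e\|_1^\theta\|P_{u/2}F_e\|_2^{1-\theta}$ for some $\theta\in(0,1)$. Now apply H\"older's inequality to the sum over $e$.
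\end{proof}

An \emph{exploration} reveals the weights one at a time, choosing each edge according to what has been seen so far. A bounded family $(\phi_e)$ is \emph{predictable} if, for some exploration, each $\phi_e$ is determined just before $e$ is revealed. It is \emph{$k$-local} if each $\phi_e$ depends only on the edges other than $e$ within distance $k$ of $e$.

\begin{lem}\label{lem:test}
If $(\phi_e)$ is predictable, then
\[
\sum_e\E[\phi_e\partial_eF]\le C\sqrt{\var F}\,\Big(\sum_e\E\phi_e^2\Big)^{1/2}.
\]
If $(\phi_e)$ is $k$-local with $k\ge1$, the same holds with $Ck^{d/2}$ in place of $C$.
\end{lem}

\begin{proof}
In both cases $\phi_e$ does not depend on $X_e$. So the left-hand side equals
\[
\frac1{p(1-p)}\Cov\Big(F,\ \sum_e(X_e-p)\phi_e\Big).
\]
In the predictable case the terms of the sum are orthogonal. In the local case each term is orthogonal to all but $Ck^d$ others. The Cauchy--Schwarz inequality concludes the proof.
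\end{proof}

\subsection{The weighted measure}

From now on, $F=F_n$ is either $\one\{T>q_n\}$, for an arbitrary sequence $(q_n)$, or $T/\sqrt{\var T}$. Put $\rho_e:=\E\partial_eF=\Inf_e(F)$. Our goal is to prove that $\|\rho\|_2\to0$. The symbol $o(1)$ refers to $n\to\infty$ with all other parameters fixed.

By Lemma~\ref{lem:test}, the map $F\mapsto(\E\partial_eF)_e$ is bounded from $L^2$, modulo constants, to $\ell^2$. In particular $\|\rho\|_2\le C$. Translating $A$ and $B$ by a vector $y$ changes $T$ by at most $2b|y|$. By Proposition~\ref{prop:smallball}, it changes $F$ by $o(1)$ in $L^2$. Hence $\|\rho-\rho_{\cdot+y}\|_2\to0$ for each fixed $y$.

Given $R\ge1$, let $\tilde\rho$ be the convolution of $\rho$ with the probability kernel on $\Z^d$ proportional to $e^{-|y|/R}$. In the Boolean case put $g(s):=(1+e^{-(s-q_n)/R})^{-1}$. In the other case put $g(s):=s/\sqrt{\var T}$. For fixed $R$ we have
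\begin{equation}\label{eq:smooth}
\|\rho-\tilde\rho\|_2\to0\qquad\text{and}\qquad\|F-g(T)\|_{L^2}\to0,
\end{equation}
the second limit again by Proposition~\ref{prop:smallball}. We choose $R=R_n\to\infty$ so slowly that \eqref{eq:smooth} still holds.

Define $w(z):=\sum_{e\ni z}\tilde\rho_e$, and let $w_e$ be the value of $w$ at a fixed endpoint of $e$. We may assume that $\rho\not\equiv0$. Then
\begin{equation}\label{eq:slow}
\|w\|_2\le C,\qquad \sup g'\to0,\qquad \text{$\log w$ and $\log g'$ are $\tfrac1R$-Lipschitz}.
\end{equation}
Thus $w$ and $g'(T)$ change by a factor $1+o(1)$ when we move by a bounded distance or change boundedly many weights.

For a nonnegative family $\phi=(\phi_e)$, and a nonnegative function $f$ of the environment and of an index along $\gamma$, define
\[
\langle\phi\rangle:=\E\Big[g'(T)\sum_ew_e\,\partial_eT\,\phi_e\Big],\qquad \bM[f]:=\E\Big[g'(T)\sum_{s=0}^{|\gamma|}w(\gamma_s)f(s)\Big].
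\]
Since $\partial_eT\in[0,1]$, we have $\partial_eg(T)=(1+o(1))g'(T)\partial_eT$. Also $\var g(T)\le1$. So Lemma~\ref{lem:test} gives
\begin{equation}\label{eq:test}
\langle\phi\rangle\le C\Big(\sum_ew_e^2\,\E\phi_e^2\Big)^{1/2}\qquad\text{for predictable }\phi,
\end{equation}
and the same bound with $Ck^{d/2}$ for $k$-local $\phi$.

If $e$ is a heavy edge of $\gamma$, then $\partial_eT=1$. Conversely, if $e$ is light and $\partial_eT>0$, then $e\in\gamma$. The second fact and \eqref{eq:smooth} yield
\begin{equation}\label{eq:rho}
\|\rho\|_2^2=\sum_e\tilde\rho_e\,\E\partial_eg(T)+o(1)\le C\langle1\rangle+o(1)\le C\bM[1]+o(1).
\end{equation}

\begin{prop}\label{prop:mass}
We have $\bM[1]\to0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:joint}]
By \eqref{eq:rho} and Proposition~\ref{prop:mass}, $\|\rho\|_2\to0$ for both choices of $F$. As $(q_n)$ is arbitrary, this proves the statements on influences. If $1-\ep=e^{-2u}$, then $\Cov(F(t),F(t^\ep))=\var(P_uF)$, which tends to zero by Lemma~\ref{lem:BKS}. The case $\ep=1$ is trivial.

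For the corollary, let $F$ be the indicator of the intersection of the $k$ events. Its influences are at most the sums of theirs. Moreover $|\Cov(F(t),\one_E(t^\ep))|\le\var(P_{2u}F)^{1/2}$, so Lemma~\ref{lem:BKS} applies again.
\end{proof}

The rest of the paper proves Proposition~\ref{prop:mass}. Let $I_s^N$ be the subpath of $\gamma$ from $\gamma_s$ to $\gamma_{s+N}$. Quantities attached to a subpath that does not exist are taken to be zero.

\begin{lem}\label{lem:M}
The measure $\bM$ has the following properties.
\begin{enumerate}
\item For fixed $N$, the indices within $N$ steps of an end of $\gamma$ have mass $o(1)$.
\item Suppose that each event $E(z)$ depends only on the edges within distance $k\ge1$ of $z$, and has probability at most $\delta$. Then
\[
\bM[\one_{E(\gamma_s)}]\le Ck^{d/2}\delta^{1/4}+o(1).
\]
In particular, $\bM[1]\le C$.
\item We have $\lim_{N\to\infty}\limsup_{n\to\infty}\bM[1/\sigma(I_s^N)]=0$.
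\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $\sup g'\cdot\sup w\to0$.

For (2), the event that $\gamma$ has no heavy edge contributes $o(1)$, by \eqref{eq:heavy} and admissibility. Outside this event, charge the index $s$ to a nearest heavy edge $e$ along $\gamma$. Let $j$ be the number of edges between them. Each pair $(e,j)$ is charged at most twice, and $w(\gamma_s)\le e^{(j+1)/R}w_e$.

Let $\phi^j_e$ be the indicator that both of the following hold when $e$ is made heavy: $E(z)$ occurs for some $z$ within distance $j$ of $e$, and a geodesic of $j$ light edges starts at an endpoint of $e$. If $E(\gamma_s)$ occurs, then $\partial_eT\,\phi_e^j=1$. The family $\phi^j$ is $(k+C(j+1))$-local. By \eqref{eq:heavy},
\[
\E\phi_e^j\le C\min\big\{(j+1)^d\delta,\ e^{-cj}\big\}\le C\delta^{1/2}e^{-cj}.
\]
The local form of \eqref{eq:test} now gives, for large $n$,
\[
\bM[\one_{E(\gamma_s)}]\le\sum_{j\ge0}2e^{(j+1)/R}\langle\phi^j\rangle+o(1)\le Ck^{d/2}\delta^{1/4}+o(1).
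\]

For (3), redrawing the weights on $I_s^N$ from $\nu_{I_s^N}$ preserves $\P$ and $\gamma$, and changes $g'(T)$ by a factor $1+o(1)$. So Proposition~\ref{prop:spread} gives
\[
\bM[1/\sigma(I_s^N)]\le C\ep+2C_\ep\bM[\one_{E_N(\gamma_s)}].
\]
Apply (2), let $N\to\infty$, and then let $\ep\to0$.
\end{proof}

\section{Upper bounding the conditional variance}\label{sec:upper}

In this section we show that, under $\bM$, the weights along the geodesic are polynomially subdiffusive.

\begin{prop}\label{prop:upper}
For every $N\ge1$ we have $\bM[v(I_s^N)]\le CN^{1-1/(4d)}+o(1)$.
\end{prop}

We may assume that $N$ is large. Put $m:=\lceil N^{1-1/(4d)}\rceil$ and $r:=\lceil N^{1/4}\rceil$.

We use Dijkstra's exploration. It processes the vertices in increasing order of $T(A,\cdot)$, breaking ties by a fixed rule, and reveals the edges incident to each. Let $\mathcal F_e$ be the information available just before $e$ is revealed. Let $\Des(e)$ be the number of vertices $z$ within distance $5dm$ of $e$ whose canonical geodesic from $A$ contains $e$ when $e$ is made light. Define the predictable family
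\[
\phi_e:=\min\Big\{1,\ \frac{\E[\Des(e)\mid\mathcal F_e]}{mr^{d-1}}\Big\}.
\]
A geodesic ending at $z$ has at most $Cm$ edges within distance $5dm$ of $z$. Hence $\sum_ew_e^2\,\E\Des(e)\le Cm\|w\|_2^2$ for large $n$. Since $\phi_e^2\le\phi_e$, the bound \eqref{eq:test} gives
\begin{equation}\label{eq:phi}
\langle\phi\rangle\le Cr^{-(d-1)/2}.
\end{equation}

Let $\Lambda$ be a translate of $[-2N,2N]^d$ that is disjoint from $B$. Let $\mathcal O$ be the $\sigma$-field of the edges outside $\Lambda$. Let $T^\circ$ be the passage time when all edges of $\Lambda$ are made heavy, and put $Z:=T^\circ-T$. Then $T^\circ$ is $\mathcal O$-measurable, $0\le Z\le CN$, and $Z=0$ unless $\gamma$ meets $\Lambda$. Call an edge of $\Lambda$ \emph{deep} if it is at distance at least $C_1m$ from the complement of $\Lambda$, where $C_1$ is a large constant.

\begin{lem}\label{lem:box}
We have
\begin{align*}
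\var(Z\mid\mathcal O)\le{}&C\,\E\Big[\sum_{e\in\Lambda}\partial_eT\,\big(\phi_e+\one\{e\text{ is not deep}\}\big)\ \Big|\ \mathcal O\Big]\\
&+Cr^2(N/m)^d\,\P(\gamma\text{ meets }\Lambda\mid\mathcal O).
\end{align*}
\end{lem}

\begin{proof}
All expectations in this proof are conditional on $\mathcal O$. For a function $U$ of the weights, put $\mu_e(U):=\E[\partial_eU\mid\mathcal F_e,\mathcal O]$. The martingale decomposition along the exploration gives
\begin{equation}\label{eq:mart}
\var U=p(1-p)\sum_{e\in\Lambda}\E\,\mu_e(U)^2 .
\end{equation}
For $e\in\Lambda$ we have $\partial_eZ=-\partial_eT$. So an edge that is not deep contributes at most $\E\partial_eT$ to $\var Z$.

Distribute the deep edges among at most $C(N/m)^d$ cubes of radius $m$, and fix one such cube $Q$. For $m<k\le2m$, let $\Sigma_k$ be the set of vertices at $\ell^\infty$-distance exactly $k$ from its centre. Let $T'$ denote passage times that avoid the edges of $Q$. A path from $A$ to $B$ that uses an edge of $Q$ must later cross $\Sigma_k$, so
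\[
T=\min\Big\{T'(A,B),\ \min_{z\in\Sigma_k}\big(T(A,z)+T'(z,B)\big)\Big\}.
\]
Define $\bar T_k$ by the same formula, with $T(A,z)$ replaced by its average over the cube of radius $r$ around $z$. Let $\bar T$ be the average of $\bar T_k$ over the $m$ values of $k$. Then $|\bar T-T|\le bdr$. Put $\bar Z:=(T^\circ-\bar T-bdr)_+$. It vanishes when $Z$ does, so
\begin{equation}\label{eq:Zbar}
|Z-\bar Z|\le2bdr\,\one\{\gamma\text{ meets }\Lambda\}.
\end{equation}

Let $e$ be a deep edge of $Q$. To bound $\partial_e\bar T_k$, use the minimizer of the environment in which $e$ is light. This shows that $\partial_e\bar T_k$ is at most the fraction of vertices, in one cube of radius $r$ centred on $\Sigma_k$, whose canonical geodesic contains $e$ in that environment. A vertex is within $\ell^\infty$-distance $r$ of $\Sigma_k$ for at most $2r+1$ values of $k$. Therefore
\[
|\partial_e\bar Z|\le\partial_e\bar T\le\min\big\{1,\ \Des(e)/(mr^{d-1})\big\}.
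\]

Suppose that $e$ is revealed while a vertex with passage time $\tau$ is being processed. At that moment, all edges incident to vertices with passage time less than $\tau$ are known. A vertex $z$ within distance $5dm$ of $e$ has $T(A,z)\le\tau+Cm$. So, whatever the unrevealed weights are, the unrevealed edges of its geodesic lie within distance $Cm$ of $e$. Thus $\Des(e)$ is determined by $\mathcal F_e$ and by edges of $\Lambda$, provided $C_1$ is large. It is then independent of $\mathcal O$ given $\mathcal F_e$, and we conclude that $|\mu_e(\bar Z)|\le\phi_e$.

For real numbers $x,y$ we have $x^2\le2|x||y|+(x-y)^2$. Apply this with $x=\mu_e(Z)$ and $y=\mu_e(\bar Z)$, and sum over the deep edges assigned to $Q$. Using \eqref{eq:mart} for $U=Z-\bar Z$, we get
\[
\sum_e\E\,\mu_e(Z)^2\le2\sum_e\E[\partial_eT\,\phi_e]+C\,\E(Z-\bar Z)^2 .
\]
Insert \eqref{eq:Zbar} and sum over the cubes $Q$.
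\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Consider the subpath with $N$ edges that starts $j$ steps after the first visit of $\gamma$ to $\Lambda$. It is determined by $\gamma$, and it can lie in $\Lambda$ only if $j\le CN$. When it does, $\mathcal O$ is determined by the weights off this subpath. The law of total variance, applied for each $j$, gives
\[
\E\Big[\sum_{s:\,I_s^N\subseteq\Lambda}v(I_s^N)\ \Big|\ \mathcal O\Big]\le CN\var(Z\mid\mathcal O).
\]
Combine this with Lemma~\ref{lem:box}. Multiply by $g'(T^\circ)$ and by the value of $w$ at the centre of $\Lambda$, take expectations, and sum over all translates $\Lambda$ disjoint from $B$. By \eqref{eq:slow}, up to a factor $1+o(1)$ we may replace $g'(T^\circ)$ by $g'(T)$, and evaluate $w$ at any point within distance $CN$.

Each subpath $I_s^N$ lies in at least $N^d$ translates. These are all disjoint from $B$ unless $s$ is within $CN$ steps of the end of $\gamma$, and such indices are negligible by Lemma~\ref{lem:M}(1). Each edge lies in at most $CN^d$ translates, and fails to be deep in at most $CmN^{d-1}$ of them. If $\gamma$ meets $\Lambda$, then at least $N$ of its vertices lie within distance $N$ of $\Lambda$. We obtain
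\[
N^d\,\bM[v(I_s^N)]\le CN\Big(N^d\langle\phi\rangle+mN^{d-1}\langle1\rangle+r^2(N/m)^dN^{d-1}\bM[1]\Big)+o(1).
\]
Both $\langle1\rangle$ and $\bM[1]$ are bounded. Together with \eqref{eq:phi}, this gives
\[
\bM[v(I_s^N)]\le C\big(N^{7/8}+N^{1-1/(4d)}+N^{3/4}\big)+o(1).\qedhere
\]
\end{proof}

\section{Lower bounding the conditional variance}\label{sec:lower}

In this section we prove Proposition~\ref{prop:mass}. Suppose that it fails, and pass to a subsequence along which $\bM[1]\ge c_0>0$. Constants may now depend on $c_0$. We shall use a large integer $L$. In this section, $o(1)$ denotes a quantity that vanishes when first $n\to\infty$ and then $L\to\infty$. Fix
\[
\ep:=\frac1{40d},\qquad H:=\lceil3\kappa/\ep\rceil,\qquad D:=\lceil\kappa H\rceil+2 .
\]

\subsection{Stages and levels}

For $i\ge0$, let $W_i:=\{z:T(A,z)\le ibL\}$. The \emph{level} of a vertex at \emph{stage} $i$ is its distance to $W_i$. For $1\le k\le L$, let $G_{i,k}$ be the set of edges with an endpoint of level less than $k$.

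The event $\{W_i=W\}$ depends only on the edges incident to $W$. A vertex of level at most $L$ belongs to $W_{i+1}$. So each vertex has level in $[1,L]$ at no more than one stage, and
\[
G_{0,1}\subseteq\dots\subseteq G_{0,L}\subseteq G_{1,1}\subseteq\dots\subseteq G_{1,L}\subseteq G_{2,1}\subseteq\cdots .
\]
We explore these sets in this order, using Dijkstra's algorithm to complete each $G_{i,1}$.

A stage is \emph{complete} if every vertex of $B$ has level greater than $L$. At a complete stage, let $s_k$ be the index of the first visit of $\gamma$ to level $k$, for $1\le k\le L$. From the index $s_1$ on, $\gamma$ avoids $W_i$. The passage times from $A$ to the vertices $\gamma_{s_k}$ lie in $(ibL,(i+1)bL]$. Hence $s_L-s_1\le\kappa L$, and different stages give different indices.

Let $\bP$ be the probability measure on triples (environment, $i$, $k$) defined as follows. The environment and the stage $i$ have weight proportional to
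\[
g'(T)\,w(\gamma_{s_1})\,\one\{i\text{ is complete}\}\,d\P,
\]
and $k$ is independent and uniform on $\{1,\dots,L\}$. Each index of $\gamma$ is within $\kappa L$ steps of an end of $\gamma$, or of the index $s_1$ of a complete stage. By Lemma~\ref{lem:M}(1), the normalizing constant is at least $c/L$ for large $n$. Consequently, for $f\ge0$ and large $n$,
\begin{equation}\label{eq:dom}
\bE f(s_k)\le C\,\bM[f],
\end{equation}
with $C$ independent of $L$.

We use two further properties of $\bP$. First, let $I$ be a subpath of $\gamma$ of bounded length that starts at or after $s_1$ and is determined by $\gamma$, $W_i$ and $k$. The weights on $I$ play no role in determining $W_i$. So under $\bP$, given $i$, $k$, $\gamma$ and the other weights, they have density $1+o(1)$ with respect to $\nu_I$. Second, shifting $k$ by a fixed amount changes the expectation of a quantity bounded by $C\log L$ by $o(1)$. We use both without further comment.

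For $k+\ell\le L$, define the \emph{block} $I(k,\ell)$ as the part of $\gamma$ between the indices $s_k$ and $s_{k+\ell}$. It is \emph{short} if it has at most $H\ell$ edges. Since $s_L-s_1\le\kappa L$,
\begin{equation}\label{eq:length}
\bE|I(k,\ell)|\le\kappa\ell .
\end{equation}
The block has at least $\ell$ edges. So \eqref{eq:mono}, \eqref{eq:dom} and Lemma~\ref{lem:M}(3) give
\begin{equation}\label{eq:delta}
\bE\big[1/\sigma(I(k,\ell))\big]\le\delta(\ell)+o(1),
\end{equation}
where $\delta(\ell)\to0$ as $\ell\to\infty$, and $\delta$ does not depend on $L$.

\subsection{The rank test}

The \emph{rank} of a value $x$ in the law of a variable $S$ is $\P(S<x)-\P(S>x)$. It lies in $[-1,1]$, and it has mean zero when $x$ is drawn from that law.

Let $z$ be any vertex with level $k\in[1,L]$ at stage $i$. Let $\pi_z$ be the canonical geodesic from $A$ to $z$ in the graph $G_{i,k}$. Once $\pi_z$ has left $W_i$, it does not return. For $\ell$ with $k-D\ell\ge1$, consider the part $I$ of $\pi_z$ between its first visits to the levels $k-D\ell$ and $k-D\ell+\ell$. We call it the \emph{$\ell$-block} of $z$.

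If $|I|\le H\ell$, let $\nu^-$ be the conditional law under $\P$ of the weights on $I$, given $W_i$, $\pi_z$ and the other weights in $G_{i,k}$. Let $\xi_\ell(z)$ be the rank of the actual value $S(I)$ in its law under $\nu^-$. In all other cases put $\xi_\ell(z):=0$. Thus $\xi_\ell(z)$ is known as soon as $G_{i,k}$ has been explored.

If $z=\gamma_{s_k}$, then $\pi_z$ is the initial part of $\gamma$, and the $\ell$-block of $z$ is $I(k-D\ell,\ell)$. For a short block $I=I(k,\ell)$ with $k+D\ell\le L$, define
\[
\xi(k,\ell):=\xi_\ell(\gamma_{s_{k+D\ell}}),\qquad \xi'(k,\ell):=\text{the rank of $S(I)$ under }\nu_I .
\]
Otherwise let both be zero. The \emph{bias} at scale $\ell$ is
\[
\beta(\ell):=\bE|\xi'(k,\ell)-\xi(k,\ell)| .
\]

\begin{lem}\label{lem:sign}
We have $\xi(k,\ell)\le\xi'(k,\ell)$. Consequently, $\beta(\ell)=-\bE\,\xi_\ell(\gamma_{s_k})+o(1)$.
\end{lem}

\begin{proof}
Let $I=I(k,\ell)$ be short and put $z:=\gamma_{s_{k+D\ell}}$. By Lemma~\ref{lem:cond}, both $\nu_I$ and $\nu^-$ are given by interval constraints. If $\gamma$ is the canonical geodesic, then its initial part is $\pi_z$. So the constraints of $\nu_I$ imply those of $\nu^-$.

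Consider a constraint of $\nu_I$ on an interval that reaches neither end of $I$. It comes from a bypass of $\gamma$ with both endpoints in $I$. If this bypass has more than $\kappa H\ell$ edges, the constraint is vacuous. Otherwise the bypass stays at levels at most $k+\ell+\kappa H\ell<k+D\ell$. It is then a bypass of $\pi_z$ in $G_{i,k+D\ell}$, and gives the same constraint for $\nu^-$.

Hence $\nu_I$ is obtained from $\nu^-$ by tightening only constraints that reach an end of $I$. By Lemma~\ref{lem:lattice}(2), $S(I)$ is stochastically smaller under $\nu_I$. This proves the inequality between the ranks. The last claim follows because $\xi'(k,\ell)$ has mean zero under $\nu_I$.
\end{proof}

The next lemma is where the hypothesis $\bM[1]\ge c_0$ is decisive.

\begin{lem}\label{lem:bias}
For every $\eta\in(0,1)$ there are an integer $J$ and an increasing function $\Psi$ with the following property. If $\ell_1\ge1$ and $\ell_j\ge\Psi(\ell_{j-1})$ for $2\le j\le J$, then
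\[
\frac1J\sum_{j=1}^J\beta(\ell_j)\le4\eta+o(1).
\]
\end{lem}

\begin{proof}
We require $\Psi(\ell)\ge D\ell$. Then the $\ell_j$-blocks of a vertex $z$ are edge-disjoint, and those with smaller $j$ come later along $\pi_z$.

\emph{Step 1: orthogonal ranks.} Fix $z$, and work on the event that it has level $k$ at stage $i$. Let $\mathcal H_j$ be generated by $W_i$, $\pi_z$ and all weights in $G_{i,k}$, except those on the $\ell_{j'}$-blocks with $j'<j$ that have at most $H\ell_{j'}$ edges. Put
\[
\tilde\xi_j(z):=\E[\xi_{\ell_j}(z)\mid\mathcal H_j],\qquad\Phi(z):=\frac1J\sum_{j=1}^J\tilde\xi_j(z),
\]
and let $\Phi(z):=0$ if $z$ never has level in $[1,L]$. The $\sigma$-fields $\mathcal H_j$ decrease, and $\E[\tilde\xi_j(z)\mid\mathcal H_{j+1}]=0$. So the $\tilde\xi_j(z)$ are orthogonal. Since $z$ has at most one pair $(i,k)$, we obtain
\begin{equation}\label{eq:rare}
\P(\Phi(z)\le-\eta)\le\frac1{J\eta^2}.
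\end{equation}

\emph{Step 2: comparison with the original ranks.} For $j=1$ we have $\tilde\xi_1=\xi_{\ell_1}$. For $j\ge2$, the averaging that defines $\tilde\xi_j(z)$ changes at most $r:=HJ\ell_{j-1}$ weights, all lying after the $\ell_j$-block $I$. This affects only the constraints that reach the last vertex of $I$, and changes them by at most $r$. By Lemma~\ref{lem:lattice}(3),
\[
|\tilde\xi_j(z)-\xi_{\ell_j}(z)|\le2\,\nu^-\big(|S^--S(I)|\le r+1\big).
\]
Here $S(I)$ is the actual value, and $S^-$ is the total of a sample from $\nu^-$.

Take $z=\gamma_{s_k}$ and average over the weights on $I$ with respect to $\nu_I$. This does not change $\nu^-$. By \eqref{eq:lc}, the average of the right-hand side is at most $Cr/\sigma(I)$. In view of \eqref{eq:delta}, for any given $J$ we can choose $\Psi$ so that
\begin{equation}\label{eq:close}
\bE\big|\tilde\xi_j(\gamma_{s_k})-\xi_{\ell_j}(\gamma_{s_k})\big|\le\eta+o(1)\qquad\text{for all }j.
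\end{equation}

\emph{Step 3: the test.} There are integers $R_0$ and $R_1$, depending only on $\eta$, $c_0$, $d$ and $G$, such that with $\bP$-probability at least $1-\eta-o(1)$:
\begin{itemize}
\item one of the $R_0$ edges of $\gamma$ preceding the index $s_{k+R_0}$ is heavy;
\item $s_{k+R_0}-s_k\le R_1$.
\end{itemize}
Indeed, choose $R_0$ by \eqref{eq:dom}, \eqref{eq:heavy} and Lemma~\ref{lem:M}(2), and then choose $R_1$ by \eqref{eq:length}. Both endpoints of this heavy edge have level at least $k$. So it does not belong to $G_{i,k}$.

Let $\phi_e$ be the indicator of the following event: some vertex $z$ within distance $R_1$ of $e$, with level $k'\in[1,L]$ at some stage $i'$, satisfies $e\notin G_{i',k'}$ and $\Phi(z)\le-\eta$. This family is predictable for the exploration by stages. By \eqref{eq:rare}, $\E\phi_e\le CR_1^d/(J\eta^2)$.

If the two properties above hold and $\Phi(\gamma_{s_k})\le-\eta$, then the heavy edge $e$ has $\partial_eT\,\phi_e=1$. By \eqref{eq:dom} and \eqref{eq:test},
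\[
\bP\big(\Phi(\gamma_{s_k})\le-\eta\big)\le\eta+CR_1\langle\phi\rangle+o(1)\le\eta+\frac{CR_1^{1+d/2}}{\eta\sqrt J}+o(1).
\]
Choose $J$ so that the right-hand side is at most $2\eta+o(1)$. Since $\Phi\ge-1$, we get $\bE\,\Phi(\gamma_{s_k})\ge-3\eta-o(1)$. The lemma now follows from \eqref{eq:close} and Lemma~\ref{lem:sign}.
\end{proof}

\subsection{Growth at scales with small bias}

Define
\[
u(\ell):=\bE\log\sigma(I(k,\ell))\ge0 .
\]

\begin{lem}\label{lem:growth}
There are constants $K\ge2$, $\eta>0$ and $\ell_0$ such that, if $\ell\ge\ell_0$ and $\beta(\ell)\le5\eta$, then
\[
u(K\ell)\ge u(\ell)+\big(\tfrac12-2\ep\big)\log K-o(1).
\]
\end{lem}

\begin{proof}
We may assume that $k+(K+D)\ell\le L$. Let $I:=I(k,K\ell)$, and let $\hat\E$ denote expectation over its weights under $\nu_I$. For $0\le j<K$, let $I_j:=I(k+j\ell,\ell)$, and let $\xi_j$ and $\xi_j'$ be the two ranks attached to this block. Put $Y_j:=\hat\E\,\sigma(I_j)$. By \eqref{eq:mono}, $Y_j\le\sigma(I)$.

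Let $\mathcal N$ be the set of $j$ such that
\[
I_j\text{ is short},\qquad\hat\E|\xi'_j-\xi_j|\le1/K,\qquad Y_j\ge C_0,
\]
where $C_0$ is a large constant. If $Y_j<C_0$, then $\hat\E[1/\sigma(I_j)]>1/C_0$. By Markov's inequality, \eqref{eq:length} and \eqref{eq:delta},
\[
1-\frac{\bE|\mathcal N|}K\le\frac\kappa H+5\eta K+C_0\delta(\ell)+o(1).
\]
Once $K$ has been fixed, we choose $\eta$ and $\ell_0$ so that this is at most $\ep+o(1)$.

Let $j\in\mathcal N$. The rank $\xi'_j$ has mean zero given the weights off $I_j$. Let $S^*$ be a conditionally independent copy of $S(I_j)$ given those weights. By \eqref{eq:lc} and the choice of $C_0$,
\begin{equation}\label{eq:cov}
\hat\E[\xi'_jS(I)]=\hat\E[\xi'_jS(I_j)]=\tfrac12\hat\E|S(I_j)-S^*|\ge cY_j .
\end{equation}

Now let $j,j'\in\mathcal N$ with $j'\ge j+D+H$. Since $I_{j'}$ is short, all its vertices have level at least $k+(j+D)\ell$. So none of its edges lies in $G_{i,k+(j+D)\ell}$, and $\xi_j$ does not depend on its weights. Hence $\hat\E[\xi_j\xi'_{j'}]=0$, and therefore $|\hat\E[\xi'_j\xi'_{j'}]|\le1/K$. It follows that
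\[
\hat\E\Big(\sum_{j\in\mathcal N}\xi'_j\Big)^2\le CK .
\]
Summing \eqref{eq:cov} and using the Cauchy--Schwarz inequality, we get
\[
\sum_{j\in\mathcal N}Y_j\le C\sqrt K\,\sigma(I).
\]

Thus at most $CK^{1-\ep}$ elements of $\mathcal N$ have $Y_j>K^{-1/2+\ep}\sigma(I)$. Fix $K$ so large that $CK^{1-\ep}\le\ep K$. Since $Y_j\le\sigma(I)$ for every $j$,
\[
\log\sigma(I)-\frac1K\sum_{j=0}^{K-1}\log Y_j\ge\Big(\frac{|\mathcal N|}K-\ep\Big)\Big(\frac12-\ep\Big)\log K .
\]
By Jensen's inequality, $\log Y_j\ge\hat\E\log\sigma(I_j)$. Taking expectations under $\bP$ gives
\[
u(K\ell)-u(\ell)\ge(1-2\ep)\big(\tfrac12-\ep\big)\log K-o(1),
\]
which implies the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mass}}

Take $K$, $\eta$ and $\ell_0$ from Lemma~\ref{lem:growth}. For this $\eta$, take $J$ and $\Psi$ from Lemma~\ref{lem:bias}. Choose $J$ ranges of scales
\[
\{m_j,Km_j,\dots,K^{r_j}m_j\},\qquad1\le j\le J,
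\]
such that
\[
m_1\ge\ell_0,\qquad K^{r_j}\ge m_j^{1/\ep},\qquad m_{j+1}\ge\Psi(K^{r_j}m_j).
\]
We may take $m_1$ as large as we like. These choices do not depend on $L$ or $n$. Now let $L$ be large, and then let $n$ be large.

Apply Lemma~\ref{lem:bias} to the scale of largest bias in each range. There are only finitely many possible selections, so for some $j$ every scale in the $j$th range has bias at most $5\eta$. Put $\ell:=K^{r_j}m_j$. Iterating Lemma~\ref{lem:growth} through this range gives
\begin{equation}\label{eq:low}
u(\ell)\ge\big(\tfrac12-2\ep\big)\log K^{r_j}-o(1)\ge\big(\tfrac12-3\ep\big)\log\ell-o(1).
\end{equation}

For the opposite bound, let $N:=\lceil\ell^{1+\ep}\rceil$ and $I:=I(k,\ell)$. If $|I|\le N$, then $I\subseteq I_{s_k}^N$, unless $s_k$ is within $N$ steps of the end of $\gamma$. That exception has probability $o(1)$. By \eqref{eq:mono}, \eqref{eq:dom} and Proposition~\ref{prop:upper},
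\[
\bE\big[v(I)\one\{|I|\le N\}\big]\le CN^{1-1/(4d)}+o(1).
\]
If $|I|>N$, then $\log\sigma(I)\le\log(1+|I|)\le|I|\log(1+N)/N$. By \eqref{eq:length}, this case contributes at most a constant to $u(\ell)$. Jensen's inequality therefore yields
\[
u(\ell)\le\frac{1+\ep}2\Big(1-\frac1{4d}\Big)\log\ell+C\le\Big(\frac12-\frac9{80d}\Big)\log\ell+C,
\]
where $C$ does not depend on $\ell$, $L$ or $n$. Since $3\ep=6/(80d)$, this contradicts \eqref{eq:low} when $m_1$ is large. Hence $\bM[1]\to0$. \qed

\end{document}
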